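# Manin's conjecture for Châtelet's cubic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Manin's conjecture, with Peyre's constant, for the cubic surfaces $y^2-az^2=(x-a_1)(x-a_2)(x-a_3)$ and the usual height on $\mathbb P^3$. These surfaces are not rational over $\mathbb Q$. The proof combines Nair–Tenenbaum bounds with an estimate for triple divisor sums that holds on average over any set of shifts slightly denser than the squares.

**Keywords:** Manin's conjecture, cubic surfaces, conic bundles, divisor correlations, Brauer–Manin obstruction.

**2020 Mathematics Subject Classification:** primary 11D45; secondary 11N37, 14G05.

## 1. Introduction

Let $a$ be a non-square integer, let $a_1,a_2,a_3$ be distinct integers, and put $f(x):=\prod_i(x-a_i)$. Châtelet's cubic surface [9] is the closure $X\subset\mathbb P^3$ of
$$y^2-az^2=f(x).\tag{1.1}$$
It has two conjugate singular points of type $\mathbf A_2$, and its minimal desingularisation $\widetilde X$ has Picard rank 3. Write $H$ for the usual height of $(1:x:y:z)$. The counting function for the complement of the lines is
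$$N(B):=|\{(x,y,z)\in\mathbb Q^3:\ y^2-az^2=f(x)\ne0,\ H\leqslant B\}|.$$
Manin's conjecture predicts that $N(B)\sim cB(\log B)^2$, with the constant $c$ described by Peyre [18] and Batyrev–Tschinkel [1].

Among cubic surfaces, the conjecture is known for a number of singular examples, including the types $3\mathbf A_2$ [1], $\mathbf E_6$ [3], $\mathbf D_5$ [8] and $2\mathbf A_2+\mathbf A_1$ [14]. See also the recent preprint [21] on Cayley's cubic. All of these are rational over $\mathbb Q$.

Equation (1.1) also has a model of degree 4, which carries a different anticanonical height. For that model the conjecture was proved by La Bretèche, Browning and Peyre [4] when $a=-1$, following an upper bound of Browning [6]. The general case is due to Woo [20]. These results do not apply to the cubic model, for which we prove the following.

**Theorem 1.1.** *For every non-square integer $a$ and all distinct integers $a_1,a_2,a_3$, we have*
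$$N(B)\sim \tfrac13\,\omega_H\big(\widetilde X(\mathbb A)^{\rm Br}\big)\,B(\log B)^2\qquad(B\to\infty),$$
*where $\omega_H$ is Peyre's Tamagawa measure. The constant is positive and equals the conjectured one.*

Since ${\rm Br}\,\widetilde X/{\rm Br}\,\mathbb Q$ has order 4, the surface $X$ is not rational over $\mathbb Q$. It fails weak approximation whenever $a<0$. As far as we know, the conjecture had not been established for any irrational cubic surface. Our argument gives no explicit error term, and it uses the rationality of the roots of $f$.

We count points on the conics $x=t/s$ and sum their Peyre constants, as in Frei–Loughran–Sofos [10]. Write $s=h\ell^2$ with $h$ squarefree, and let $r(n)$ be the number of ideals of norm $|n|$ in $\mathbb Q(\sqrt a)$. For $|t|\asymp s$, the conic above $t/s$ contributes about
$$B\,\frac{\ell}{s^2}\,r(h)\,r(t-a_1s)\,r(t-a_2s)\,r(t-a_3s).$$
The factor $\ell$ has no counterpart in degree 4. Because of it, every dyadic range of $(h,\ell)$ contributes equally. We must therefore evaluate a triple correlation while the shift $s\asymp S$ runs through as few as $S^{1/2+\delta}$ values. This is done in Theorem 3.1. The remaining ranges are handled by a sieve bound that loses no logarithm.

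## 2. Notation

Let $\mathcal O$, $D$ and $\chi$ be the ring of integers, the discriminant and the quadratic character of $\mathbb Q(\sqrt a)$, so that $r=1*\chi$. Multiplicative functions other than characters are evaluated at absolute values. Put
$$\Delta:=2a\prod_{i<j}(a_i-a_j),\qquad L_i:=t-a_is,\qquad F:=L_1L_2L_3,\qquad \mathcal L:=\log B.$$
We write $\tau$ for the divisor function and $e(u):={\rm e}^{2\pi iu}$.

A variable function is called *tame* if it is smooth, is supported in a fixed compact subset of its domain, and has uniformly bounded derivatives of each order. Implied constants may depend on these data, on $a,a_1,a_2,a_3$, and on an arbitrarily small $\varepsilon>0$.

For a place $v$ and $x\in\mathbb Q_v$ with $f(x)\neq0$, define
$$\omega_v(x):=\int_{y^2-az^2=f(x)}\frac{{\rm d}y}{|2az|_v\max(1,|x|_v,|y|_v,|z|_v)}.$$
Rescaling $(y,z)$ shows that $\omega_p$ is locally constant, that $\omega_\infty$ is continuous, and that $\omega_\infty\ll|f|^{-1/2}$.

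Let $\mathbf b$ be the indicator function of those $(x_v)_v$ whose Hilbert symbols satisfy
$$\prod_v(a,x_v-a_i)_v=1\qquad(1\leqslant i\leqslant3).\tag{2.1}$$
If $p\nmid\Delta$ and $\omega_p(x_p)\ne0$, the symbols at $p$ are trivial. Indeed, for inert $p$ the valuation of $f(x_p)$ is even, and hence so is that of each $x_p-a_i$. Finally, set
$$I(\phi):=L(1,\chi)^4\int\mathbf b\;\phi(x_\infty)\,{\rm d}x_\infty\prod_p\Big(1-\frac1p\Big)^3\Big(1-\frac{\chi(p)}p\Big)^4\omega_p(x_p)\,{\rm d}x_p.\tag{2.2}$$
The product converges, because $\int\omega_p=p^{-2}|\widetilde X(\mathbb F_p)|=1+(3+4\chi(p))/p+p^{-2}$ for large $p$. In particular, $I(\phi)\ll\int|\phi|$.

## 3. Statement of results

Let $S\geqslant2$ and $1\leqslant D_1,D_2,D_3\ll\sqrt S$, and let $W$ be tame on $(0,\infty)^3\times\mathbb R^2$. For $\mathbf d\in\mathbb N^3$, write
$$W_{\mathbf d}(s,t):=W\Big(\frac{d_1}{D_1},\frac{d_2}{D_2},\frac{d_3}{D_3},\frac sS,\frac tS\Big).$$
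Given a periodic function $\rho$ on $\mathbb Z^3\times\mathbb Z$, we compare
$$T(s;\rho):=\sum_{\mathbf d}\sum_{\substack{t\in\mathbb Z\\ d_i\mid L_i\ (1\leqslant i\leqslant3)}}\rho(\mathbf d,t)W_{\mathbf d}(s,t),\qquad T^*(s;\rho):=\sum_{\mathbf d}\mathfrak m(\mathbf d)\int_{\mathbb R} W_{\mathbf d}(s,t)\,{\rm d}t,$$
where $\mathfrak m(\mathbf d)$ is the mean value of $\rho(\mathbf d,t)\prod_i1_{d_i\mid L_i}$ over $t\in\mathbb Z$.

**Theorem 3.1.** *Let $0<\delta\leqslant1$ and $\eta:=\delta/300$. For every finite set $\mathcal S$ of positive integers,*
$$\sum_{s\in\mathcal S}\sup_\rho|T(s;\rho)-T^*(s;\rho)|\ll_\delta\big(|\mathcal S|+S^{1/2+\delta}\big)S^{1-\eta}.$$
*The supremum is over all $\rho$ with $|\rho|\leqslant1$ that have a common period $M\leqslant S^\eta$ in the four variables.*

*Remarks.* (i) Triple divisor sums have been evaluated on average over an interval of shifts by Browning [7] and Blomer [2], and for almost all shifts in [15]. Those statements do not reach the sparse sets needed here.

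(ii) The saving comes from the large dimension of the representations of ${\rm PGL}_2(\mathbb F_p)$. This principle is familiar from Gowers [12]. Pascadi [17] has used the characters of such groups to bound bilinear forms in Kloosterman sums.

## 4. Proof of Theorem 3.1

Put $\lambda_1:=a_3-a_2$ and $\lambda_2:=a_3-a_1$, so that
$$L_1-L_2=(a_2-a_1)s,\qquad \lambda_2L_2-\lambda_1L_1=(a_2-a_1)L_3.\tag{4.1}$$
In this section $q$ is squarefree and coprime to $\Delta$, and $\mathbb P_q:=\prod_{p\mid q}\mathbb P^1(\mathbb F_p)$.

For distinct $P,P'\in\mathbb P^1(\mathbb F_p)$, let $g=g_{P,P'}\in{\rm PGL}_2(\mathbb F_p)$ act by $\lambda_2$ on the line $P$ and by $\lambda_1$ on the line $P'$. Define
$$K_{P,P'}(u,v):=1_{u\ne P}1_{v\ne P}\big(1_{v=gu}-1/p\big).$$
For $P,P'\in\mathbb P_q$ distinct modulo every $p\mid q$, let $K_{P,P'}$ be the product of these kernels, and put
$$[\Phi_1,\Phi_2]_{P,P'}:=\sum_{u,v\in\mathbb P_q}K_{P,P'}(u,v)\Phi_1(u)\overline{\Phi_2(v)}.$$
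The construction is equivariant under ${\rm SL}_2(\mathbb Z)$. Norms below refer to counting measure.

**Lemma 4.1.** *The average $\mathbb E$ over all such pairs $(P,P')$ satisfies*
$$\mathbb E\,\big|[\Phi_1,\Phi_2]_{P,P'}\big|^2\ll q^{-1+\varepsilon}\|\Phi_1\|_2^2\|\Phi_2\|_2^2.$$

*Proof.* Let ${\rm St}$ be the Steinberg representation, realised on the functions on $\mathbb P^1(\mathbb F_p)$ with sum zero. Let $\Pi$ be the orthogonal projection onto ${\rm St}$, and $\pi_P$ the orthogonal projection onto the line spanned by $\Pi1_{\{P\}}$. The local kernel represents the operator $g(\Pi-\pi_P)=g\Pi-\pi_P$. We may therefore assume that $\Phi_1,\Phi_2\in\bigotimes_p{\rm St}$.

By Cauchy's inequality, at the cost of a factor $q^\varepsilon$ it suffices to treat an operator $U=\bigotimes_pU_p$ in which each $U_p$ is either $g$ or $\pi_P$. With $Z_i:=\Phi_i\Phi_i^*$ and the Hilbert–Schmidt inner product,
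$$\mathbb E|\langle U\Phi_1,\Phi_2\rangle|^2=\Big\langle\Big(\bigotimes_p\mathcal T_p\Big)Z_1,Z_2\Big\rangle,\qquad \mathcal T_p(Z):=\mathbb E\,U_pZU_p^*.$$

If $U_p=\pi_P$, then $\mathcal T_p(Z)=(p+1)p^{-2}\,\Pi\,{\rm diag}(Z)\,\Pi$, and so $\|\mathcal T_p\|\leqslant2/p$.

Suppose that $U_p=g$. This element is uniformly distributed in a regular split conjugacy class. Hence $\mathcal T_p$ acts on an irreducible constituent $\pi$ of ${\rm End}({\rm St})$ by the scalar ${\rm tr}\,\pi(g)/\dim\pi$. By the character table [11; §5.2], this has modulus at most $2/p$ when $\dim\pi>1$. The only one-dimensional constituent is the line of scalars, since ${\rm St}$ is irreducible and is not isomorphic to its quadratic twist. Thus
$$\mathcal T_p(Z)=p^{-1}{\rm tr}(Z)\,{\rm Id}+\mathcal T_p'(Z),\qquad\|\mathcal T_p'\|\leqslant2/p.$$

Now expand the tensor product. Each of the $O(q^\varepsilon)$ terms is $\ll q^{-1+\varepsilon}\|Z_1'\|\,\|Z_2'\|$, where $Z_i'$ is a partial trace of $Z_i$. As $Z_i'$ is positive semi-definite, $\|Z_i'\|\leqslant{\rm tr}\,Z_i'=\|\Phi_i\|_2^2$. ∎

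We shall use the following standard fact twice.

$(*)$ A symmetric convex set of area $V$ contains $O(1+V/q)$ primitive vectors of $\mathbb Z^2$ with a given image in $\mathbb P_q$.

Indeed, these vectors lie in a lattice of index $q$. If they are collinear there are at most two of them. Otherwise the set contains $O(V/q)$ points of that lattice.

Let $M$ be coprime to $q$. For $i=1,2$, consider
$$A_i(n):=W_i\Big(\frac nS\Big)\sum_{\substack{c\geqslant1\\(c,q)=1}}\frac{w_i(c/R_i)}c\sum_{\substack{b\bmod c\\(b,c)=1}}\kappa_i(c,b)\,e\Big(\frac{bn}c\Big).\tag{4.2}$$
Here $W_i$ is tame on $\mathbb R$ and $w_i$ is tame on $(0,\infty)$. The function $\kappa_i$ is $M$-periodic on $\mathbb Z^2$, with $|\kappa_i|\leqslant1$ and $\kappa_i(c,b+c)=\kappa_i(c,b)$. Put
$$C(k):=\sum_{\substack{n_1-n_2=k\\ \lambda_1n_1\equiv\lambda_2n_2\ ({\rm mod}\ q)}}A_1(n_1)\overline{A_2(n_2)}.\tag{4.3}$$

**Lemma 4.2.** *For $q\ll\sqrt S$ and $R_1,R_2\ll M\sqrt S$, we have*
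$$\sum_{(k,q)=1}|C(k)|^2\ll\frac{M^7S^{2+\varepsilon}}q\Big(1+\frac S{q\max(R_1,R_2)^2}\Big).$$

*Proof.* Put $V:=S/q$, so that $V\gg q$. Set $\varrho_i:=R_i/\sqrt V$ and
$$g_\beta:=\begin{pmatrix}V^{-1/2}&-\beta V^{1/2}\\0&V^{1/2}\end{pmatrix},\qquad \phi_i(v_1,v_2):=\frac{w_i(v_1)}{v_1}\widehat W_i\Big(-\frac{v_2}{v_1}\Big).$$
The $\phi_i$ are Schwartz functions vanishing near the origin.

Apply Poisson summation to $\widehat A_i(\alpha):=\sum_nA_i(n)e(-n\alpha)$ at $\alpha=(\beta+j)/q$, and substitute $m=bq-jc$. Since $(c,m)=(c,bq)$, we get
$$\widehat A_i\Big(\frac{\beta+j}q\Big)=\frac S{R_i}\Phi_{i,\beta}(P_j),\qquad \Phi_{i,\beta}(u):=\sum_{\substack{(c,m)=1\\(c:m)=u}}\kappa_i(c,\bar qm)\,\phi_i\Big(\frac{(c,m)g_\beta}{\varrho_i}\Big).$$
Here $P_j:=(1:-j)\in\mathbb P_q$ and $q\bar q\equiv1\pmod M$. Write also $P_\infty:=(0:1)$.

The conditions $\lambda_1n_1\equiv\lambda_2n_2\pmod q$ and $(n_1-n_2,q)=1$ are jointly detected by
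$$\frac1q\sum_{b_1,b_2\bmod q}e\Big(\frac{b_2n_2-b_1n_1}q\Big)\prod_{p\mid q}\Big(1_{p\mid\lambda_2b_1-\lambda_1b_2}-\frac1p\Big).$$
The product over $p$ equals $K_{P_\infty,P_j}(P_{j+b_1},P_{j+b_2})$. Parseval's formula therefore gives
$$\sum_{(k,q)=1}|C(k)|^2=\frac{S^4J}{q^2R_1^2R_2^2},\qquad J:=\int_0^1\frac1q\sum_{j\bmod q}\big|[\Phi_{1,\beta},\Phi_{2,\beta}]_{P_\infty,P_j}\big|^2{\rm d}\beta.\tag{4.4}$$
The sum over $j$ averages over the second point of the pair. A change of basis will turn the integral into an average over the first.

Let $\Omega$ be the set of matrices in ${\rm SL}_2(\mathbb R)$ with entries of modulus at most 4. For $Y\in\{1,2,4,\dots\}$, put
$$\Gamma_Y(\beta):=\{\gamma\in{\rm SL}_2(\mathbb Z):\ {\rm diag}(Y,1/Y)\,\gamma g_\beta\in\Omega\}.$$
Take a reduced oriented basis $\mathbf e_1,\mathbf e_2$ of $\mathbb Z^2g_\beta$, and choose $Y$ with $1/Y<|\mathbf e_1|\leqslant2/Y$. The bases $\mathbf e_1,\mathbf e_2+n\mathbf e_1$ with $0\leqslant n<Y^2$ all give elements of $\Gamma_Y(\beta)$. Hence
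$$\sum_YY^{-2}|\Gamma_Y(\beta)|\geqslant1.\tag{4.5}$$

Let $\vartheta(v):=|v|^4/(1+|v|^2)^4$. By Fourier inversion, uniformly for $\sigma\in\Omega$,
$$\phi_i(v\sigma)=\vartheta(v)\int_{\mathbb R^2}c_{i,\sigma}(\xi)e(v\cdot\xi)\,{\rm d}\xi,\qquad c_{i,\sigma}(\xi)\ll(1+|\xi|)^{-3}.$$
For $\gamma\in\Gamma_Y(\beta)$, substitute $(c,m)=v\gamma$ and write $v_Y:=(v_1/Y,Yv_2)$. Then $\Phi_{i,\beta}(u\gamma)$ is the integral against $c_{i,\sigma}(\xi)$ of
$$\Psi_i(u):=\sum_{\substack{v\ {\rm primitive}\\(v_1:v_2)=u}}\kappa_i'(v)\,e(v_Y\cdot\xi/\varrho_i)\,\vartheta(v_Y/\varrho_i),\qquad|\kappa_i'|\leqslant1.$$
The function $\Psi_i$ is determined by $Y$, $\xi$ and $\gamma\bmod M$. It does not otherwise depend on $\beta$ or $\gamma$.

By $(*)$, the sum of $\vartheta(v_Y/\varrho_i)$ over the primitive $v$ in one class $u$ is $\ll1+\varrho_i^2/q\ll M^2$. For any $\varrho>0$, there are $O(\varrho^2)$ integer vectors with $v_2\ne0$ and $|v_Y|\leqslant\varrho$. The remaining primitive vectors are $\pm(1,0)$. Hence
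$$\|\Psi_i\|_2^2\leqslant\|\Psi_i\|_\infty\|\Psi_i\|_1\ll M^2\{\varrho_i^2+\theta(Y\varrho_i)\},\qquad\theta(u):=\min(u,1/u)^4.\tag{4.6}$$

The first column $(c_1,c_2)$ of $\gamma\in\Gamma_Y(\beta)$ is primitive, with $|c_1|\leqslant4\sqrt V/Y$ and $|c_2|\leqslant4Y\sqrt V$. Moreover $P_\infty\gamma^{-1}=(-c_2:c_1)$. By $(*)$, each point of $\mathbb P_q$ arises in this way from $O(V/q)$ columns.

For a given column, the number of corresponding $\gamma\in\Gamma_Y(\beta)$ has integral $O(1/V)$ over $0\leqslant\beta<1$. To see this, note that changing the second column amounts to translating $\beta$ by an integer. The integral is thus the measure of the set of $\beta\in\mathbb R$ for which one fixed matrix lies in $\Gamma_Y(\beta)$. For two such values $\beta,\beta'$, the matrix $g_\beta^{-1}g_{\beta'}$ is bounded, and its upper right entry is $V(\beta-\beta')$.

Insert (4.5) into $J$, apply Cauchy's inequality to the $\xi$-integrals, and sum over the at most $M^3$ classes $\gamma\bmod M$. As $j$ varies, $P_j\gamma^{-1}$ runs through all points distinct from $P_\infty\gamma^{-1}$ modulo every $p\mid q$. We obtain
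$$J\ll M^3\sum_Y\frac1{Y^2}\sup_{\xi_1,\xi_2,\gamma\bmod M}\frac1{q^2}\sum_{P,P'}\big|[\Psi_1,\Psi_2]_{P,P'}\big|^2.$$
We have $\theta\leqslant1$ and $\sum_YY^{-2}\theta(Y\varrho_1)\ll\varrho_1^2$. Lemma 4.1 and (4.6) therefore yield
$$J\ll M^7q^{-1+\varepsilon}\varrho_1^2(\varrho_2^2+1).$$
The same bound holds with the indices interchanged. Substituting into (4.4) proves the lemma. ∎

We now prove Theorem 3.1. We may assume that $s\ll S$ for $s\in\mathcal S$. By Fourier inversion, we may also assume that
$$W_{\mathbf d}(s,t)=w_1(d_1/D_1)\,\overline{w_2(d_2/D_2)}\,w_3(d_3/D_3)\,W_1(L_1/S)\,\overline{W_2(L_2/S)}.$$
This is legitimate because all our bounds depend linearly on a fixed $C^n$-norm of each factor. Fix the period $M\leqslant S^\eta$, and put $Z:=S^{9\eta}$.

Write $d_3=d_0q$, where $q$ is the product of the primes that divide $d_3$ exactly once and do not divide $\Delta Ms$. A given $d_3$ contributes $O(S^{1+\varepsilon}/d_3)$ to each of $T$ and $T^*$. For $T$ this follows from the divisor bound, the values of $t$ with $L_1L_2=0$ contributing $O(S^{1/2+\varepsilon})$. For $T^*$ it follows from $|\mathfrak m(\mathbf d)|\leqslant1/[d_1,d_2,d_3]$. The possible $d_0$ satisfy $\sum d_0^{-2/3}\ll S^\varepsilon$. So the terms with $d_0>Z$ contribute $O(S^{1+\varepsilon}Z^{-1/3})$ for each $s$.

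Now fix $d_0\leqslant Z$ and $q$, and put $M_1:=Md_0$. For given $s$, the value of $\rho(\mathbf d,t)1_{d_0\mid L_3}$ is determined by the classes $\alpha_i$ of $d_i$ and $\beta_i$ of $L_i/d_i$ modulo $M_1$, for $i=1,2$. By (4.1), the corresponding part of $T$ is a linear combination, with bounded coefficients, of $M_1^4$ sums of the shape (4.3). In these sums $k=(a_2-a_1)s$ is coprime to $q$, and
$$A_i(n)=W_i\Big(\frac nS\Big)\sum_{\substack{d\equiv\alpha_i\ ({\rm mod}\ M_1)\\(d,q)=1}}w_i\Big(\frac d{D_i}\Big)1_{n\equiv\beta_id\ ({\rm mod}\ dM_1)}.$$
The condition $(d,q)=1$ changes nothing, because $(n_1n_2,q)=1$ in (4.3).

The same combination gives the corresponding part of $T^*$, once $C(k)$ is replaced by $C^*(k)$. By this we mean the mean value of the periodic part of the summand, multiplied by the integral of its smooth part.

Detect the congruence modulo $dM_1$ by additive characters, and reduce each fraction to lowest terms, writing $dM_1=jc$. This gives
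$$A_i=\sum_{j\ll D_iM_1,\ (j,q)=1}j^{-1}A_{i,j},$$
where $A_{i,j}$ has the form (4.2) with period $M_1^2$ and
$$R_i=D_iM_1/j,\qquad\kappa_i(c,b)=1_{jc\equiv\alpha_iM_1\ ({\rm mod}\ M_1^2)}\,e(-jb\beta_i/M_1).$$
Both $C$ and $C^*$ are sesquilinear, so we may treat each pair of pieces separately. Put $R:=\max(R_1,R_2)$.

If $R\leqslant S^{1/4}/Z$, each term has a period $c_1c_2q\ll S/Z^2$. Poisson summation then gives $C(k)-C^*(k)\ll S^{-10}$.

If $R>S^{1/4}/Z$, Lemma 4.2 and Cauchy's inequality give
$$\sum_{s\in\mathcal S,\ (s,q)=1}|C((a_2-a_1)s)|\ll M_1^7ZS^{5/4+\varepsilon}|\mathcal S|^{1/2}/q.\tag{4.7}$$
In $C^*(k)$ only equal fractions $b/c$ from the two factors contribute, since their denominators are coprime to $q$. Remove the condition $(b,c)=1$ by Möbius inversion. The resulting sum over the multiples $b$ of $c/n$ has $n$ terms, and by periodicity it vanishes unless $n\mid M_1^2k$. Thus
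$$C^*(k)\ll\frac Sq\sum_{c\gg R}\frac1{c^2}\sum_{n\mid(c,M_1^2k)}n\ll\frac{S^{1+\varepsilon}}{qR}.$$
Since $|\mathcal S|\ll S$, the bound (4.7) holds for $C^*$ as well.

Summing over the pieces, the classes, $q$, $d_0$ and $M$, we bound the sum in the theorem by
$$\ll S^{5/4+131\eta+\varepsilon}|\mathcal S|^{1/2}+S^{1-2\eta+\varepsilon}|\mathcal S|.$$
This suffices, because $S^{1/4}|\mathcal S|^{1/2}\leqslant S^{-\delta/2}(|\mathcal S|+S^{1/2+\delta})$. ∎

## 5. Proof of Theorem 1.1

### 5.1. Statements

From now on, $s\geqslant1$ and $t$ are coprime integers with $F\ne0$, and $s=h\ell^2$ with $h$ squarefree. Put
$$m:=hF,\qquad Y:=\frac B{\sqrt{|m|}}=\frac{B\ell}{s^2\sqrt{|f(t/s)|}},$$
$$\varpi_p:=\Big(1-\frac1p\Big)\frac{\omega_p(t/s)}{|sh\ell|_p},\qquad\varpi(s,t):=\prod_p\varpi_p.$$
Let $n(s,t)$ be the number of points counted by $N(B)$ that have $x=t/s$.

**Proposition 5.1.** *We have $n(s,t)\ll r(m)Y$, and $n(s,t)=0$ unless $s\leqslant B$ and $Y\gg1$. For $Y\geqslant1$,*
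$$n(s,t)=\frac{B\ell}{2s^2}\,\omega_\infty(t/s)\,\varpi(s,t)+O\big(B^\varepsilon\sqrt Y\big).$$

For $0<\delta<1/4$, define
$$\Sigma(\phi):=\sum_{\substack{s\geqslant1\\h>B^\delta,\ h^2\ell^3\leqslant B^{1-\delta}}}\frac\ell{s^2}\sum_t\phi(t/s)\,\varpi(s,t).$$

**Proposition 5.2.** *Fix $\delta$ and a smooth function $\phi$ with compact support in $\mathbb R\smallsetminus\{a_1,a_2,a_3\}$. Then*
$$\Sigma(\phi)=\big\{\tfrac23(1-3\delta)^2I(\phi)+o(1)\big\}\mathcal L^2\qquad(B\to\infty).$$

### 5.2. A lemma from the literature

We need the Nair–Tenenbaum bound [16] with uniformity in the polynomials. The next statement is a special case of [5; th. 3.1]. In one variable it is due to Henriot [13].

**Lemma 5.3.** *Let $G:\mathbb N^3\to[0,\infty)$ satisfy $G(\mathbf k\mathbf n)\leqslant\tau(k_1k_2k_3)^9G(\mathbf n)$ whenever $(k_1k_2k_3,n_1n_2n_3)=1$, products being taken coordinatewise. Let $T$ be large, and let $b_1,b_2,b_3\ll T^2$ be distinct integers occupying $\nu(p)$ classes modulo $p$. Then, omitting terms with a zero argument,*
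$$\sum_{n\leqslant T}G(|n+b_1|,|n+b_2|,|n+b_3|)\ll T\prod_{3<p\leqslant T}\Big(1-\frac{\nu(p)}p\Big)\sum_{k_1k_2k_3\leqslant T}G(\mathbf k)\,{\rm dens}\{n:k_j\mid n+b_j\ (1\leqslant j\leqslant3)\}.$$

Define a multiplicative majorant $r^+$ of $r$ by $r^+(p):=r(p)(1+p^{-1/2})$ for $p\nmid\Delta$, and $r^+(p^k):=(k+1)^3$ at all other prime powers. Put
$$\iota(s):=\Big(\frac s{\varphi(s)}\Big)^2,\qquad\mathcal Z_\delta:=\{x\in\mathbb R:\ |x|\leqslant1/\delta,\ \min_i|x-a_i|\geqslant\delta\}.$$

**Lemma 5.4.** *Uniformly for $s\geqslant1$ and small $\delta>0$,*
$$\sum_t\frac{r^+(m)}{\sqrt{|m|}}\ll\frac{r^+(h)\iota(s)}{h\ell},\qquad\sum_{t/s\notin\mathcal Z_\delta}\frac{r^+(m)}{\sqrt{|m|}}\ll\frac{r^+(h)\iota(s)}{h\ell}\big(\delta^{1/2}+s^{-1/8}\big).$$

*Proof.* Since $(L_i,L_j)\mid\Delta$ for $i\ne j$, we have $r^+(m)\leqslant r^+(h)\prod_jr^+(L_j)$. For $T\geqslant\sqrt s$, apply Lemma 5.3 with $n=\pm L_i$ and $G(\mathbf k)=1_{(k_1k_2k_3,s)=1}\prod_jr^+(k_j)$.

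On the support of $G$, the density is $\ll1/(k_1k_2k_3)$. The product over primes is $\ll\iota(s)(\log 2T)^{-3}$. Also $\sum_{k\leqslant T}r^+(k)/k\ll\log 2T$. Hence
$$\sum_{|L_i|\leqslant T}r^+(F)\ll T\iota(s).$$
For $T<\sqrt s$, the same sum is trivially $\ll Ts^{1/8}$.

When $\min_i|L_i|\asymp T$, we have $|f(t/s)|\gg(T/s)(1+T/s)^2$. The contribution of this range to $\sum_tr^+(F)|f(t/s)|^{-1/2}$ is therefore $\ll s\,\iota(s)\min(T/s,s/T)^{1/2}$ when $T\geqslant\sqrt s$. The smaller $T$ contribute $O(s^{7/8})$ in all. We conclude by summing over dyadic $T$, noting that $t/s\notin\mathcal Z_\delta$ forces $T\ll\delta s$ or $T\gg s/\delta$. ∎

We shall combine this lemma with $\iota(s)\leqslant\iota(h)\iota(\ell)$ and the elementary bounds
$$\sum_{h\leqslant T}\frac{r^+(h)\iota(h)}h\ll\log2T,\qquad\sum_{T\leqslant\ell<2T}\frac{\iota(\ell)}\ell\ll1.\tag{5.1}$$

### 5.3. Proof of Proposition 5.1

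Scale $(y+z\sqrt a,1,x)$ to a primitive vector $(\xi,g_0s,g_0t)\in\mathcal O\times\mathbb Z^2$ with $g_0\geqslant1$. Equation (1.1) becomes $s\,{\rm N}\xi=g_0^2F$. Hence $g_0=h\ell g$ with $g\in\mathbb N$, and
$${\rm N}\xi=mg^2.$$
Since $p^2\nmid m$ for $p\mid s$, primitivity means exactly that no rational prime divides both $\xi$ and $g$. The height is
$$j(\xi)\max\big(\|\xi\|,\ gh\ell s,\ gh\ell|t|\big).\tag{5.2}$$
Here $\|\cdot\|$ is the maximum norm in the basis $1,\sqrt a$, and $j(\xi)$ is the least $j\geqslant1$ with $j\xi\in\mathbb Z[\sqrt a]$. It depends only on $\xi$ modulo $2a\mathcal O$.

Every prime dividing $g$ splits, and exactly one of its two prime ideal factors divides $\xi$. So there is a unique factorisation
$$(\xi)=\mathfrak y^2\mathfrak n,\qquad{\rm N}\mathfrak y=g,\quad{\rm N}\mathfrak n=|m|,\quad(\mathfrak y,\bar{\mathfrak y}\bar{\mathfrak n})=1.$$
Conversely, any generator of such an ideal whose norm has the sign of $m$ gives a point.

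Write $\mathfrak y=u\mathfrak b^{-1}$, where $\mathfrak b$ belongs to a fixed set of integral representatives of the ideal classes. Then $\xi=\nu u^2$, where $\nu$ generates $\mathfrak n\mathfrak b^{-2}$ and has norm of the sign of $m$. Choose representatives for these $\nu$ modulo squares of units, with both conjugates of modulus $\asymp\sqrt{|m|}$. There are $O(r(m))$ triples $(\mathfrak n,\mathfrak b,\nu)$. Each point arises from exactly one triple and one pair $\pm u$ of non-zero elements of $\mathfrak b$.

Fix a triple and the class of $u$ modulo $2a\mathfrak b$. By (5.2), the height condition confines $u$ to a plane semi-algebraic region of bounded complexity. This region has area proportional to $B$, and lies in a disc of radius $O(\sqrt Y)$ about the origin. The first two assertions follow.

The condition $(\mathfrak y,\bar{\mathfrak y}\bar{\mathfrak n})=1$ says that no rational prime divides $\mathfrak y$ and that $(\mathfrak y,D\bar{\mathfrak n})=1$. Detect it by Möbius inversion, over integers $k\ll\sqrt Y$ and ideals $\mathfrak c\mid D\bar{\mathfrak n}$ dividing $\mathfrak y$. Each term counts $u$ in a set that is either empty or a coset of a sublattice of $k\mathcal O$. It has a main term proportional to $B$ and of size $O(Y/k^2)$, with error $O(1+\sqrt Y/k)$. On completing the sum over $k$, we get
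$$n(s,t)=c(s,t)B+O(B^\varepsilon\sqrt Y)\qquad(Y\geqslant1),$$
with $c(s,t)$ independent of $B$.

To identify $c(s,t)$, fix $(s,t)$ and let $B\to\infty$. If the conic has a rational point, it is a projective line with an anticanonical height. Peyre's theorem for $\mathbb P^1$ with an arbitrary adelic metric [18] then gives
$$c(s,t)=\tfrac12\,\omega_\infty(t/s)\prod_p(1-1/p)\,\omega_p(t/s).$$
Otherwise both sides vanish, by the Hasse principle. Since $sh\ell=s^2/\ell$, the proposition follows. ∎

### 5.4. Proof of Proposition 5.2

Implied constants in this subsection may depend on $\delta$ and $\phi$. We may assume that $\phi$ is supported in an interval containing no $a_i$.

*Local factors.* Multiply $(y,z)$ by $sh\ell$ in the definition of $\omega_p$. Since $p^2\nmid m$ for $p\mid s$, we obtain
$$\varpi_p=\Big(1-\frac1p\Big)\int_{y^2-az^2=m}\frac{{\rm d}y}{|2az|_p\max(1,|y|_p,|z|_p)}.$$
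Put $k:=v_p(m)$, and suppose first that $p\nmid2a$. For inert $p$, the integral is $(1+1/p)r(p^k)$. For split $p$, summing over the valuation of $y+z\sqrt a$ gives $(1-1/p)\{k+1+2/(p-1)\}$. In both cases,
$$(1-p^{-2})(1-2\cdot1_{p\mid m}/p)\,r(p^k)\leqslant\varpi_p\leqslant r(p^k).\tag{5.3}$$
For $p\mid2a$ we have $\varpi_p\ll k+1$. This follows from the same computation if $p$ splits, and from the compactness of the norm-one group otherwise. In particular $\varpi(s,t)\ll r^+(m)$.

*Reduction to a residue class.* Let $P>|\Delta|$ and $Q:=\prod_{p\leqslant P}p$. Write $n'$ for the largest positive divisor of $n$ coprime to $Q$. By (5.3),
$$\varpi(s,t)=r(m')\prod_{p\leqslant P}\varpi_p+O\big(P^{-1/2}r^+(m)\big).$$
By Lemma 5.4 and (5.1), the error contributes $O(P^{-1/2}\mathcal L^2)$ to $\Sigma(\phi)$.

Next let $n$ be large, and discard the pairs for which $v_p(s)>n$ or $v_p(F)>n$ for some $p\leqslant P$. In the first case $p^{\lfloor n/2\rfloor}\mid\ell$. In the second case the weight is $\ll r^+(m)/n$. The cost is therefore $O_P(\mathcal L^2/n)$. We shall let $B$, $n$ and $P$ tend to infinity in that order.

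Split the remaining pairs into classes $\mathcal C:(s,t)\equiv(s_0,t_0)\pmod M$, where $M$ is a large fixed power of $Q$. On each class, and on the support of $\phi$, the following are constant:
$$b_0:=s/s',\qquad b_i:=|L_i|/L_i',\qquad\chi(s'),\qquad\chi(L_i'),\qquad\varpi_p\ \ (p\leqslant P).$$
We may also suppose that $DQ\mid M/b_0$. Since $\chi(s')=\chi(h')$, the product $r(m')=r(h')\prod_ir(L_i')$ vanishes unless
$$\chi(s')=\chi(L_1')=\chi(L_2')=\chi(L_3')=1.\tag{5.4}$$
Fix a class that satisfies (5.4).

*The sum over $t$.* Choose a smooth function $\upsilon$ on $(0,\infty)$ with $\upsilon(u)+\upsilon(1/u)=1$ and $\upsilon(u)=0$ for $u\geqslant2$. By (5.4),
$$r(L_i')=2\sum_{d\mid L_i,\ (d,Q)=1}\chi(d)\,\upsilon(b_id^2/|L_i|).$$
Suppose that $S\leqslant s<2S$, and insert a smooth dyadic partition in each $d_i$. We get
$$U(s):=\sum_{\substack{t\equiv t_0\ ({\rm mod}\ M)\\(t,s')=1}}\phi(t/s)\prod_ir(L_i')=8\sum_{D_1,D_2,D_3}\ \sum_{k\mid s'}\mu(k)\,T(s;\rho_k).$$
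Here $D_i\ll\sqrt S$, and
$$\rho_k(\mathbf d,t):=\chi(d_1d_2d_3)\,1_{(d_1d_2d_3,Q)=1}\,1_{t\equiv t_0\ ({\rm mod}\ M)}\,1_{k\mid t}.$$
After a smooth cut-off in $s/S$, the weights are tame, because $|L_i|\asymp S$ on their support. Define $U^*(s)$ in the same way, with $T^*$ in place of $T$.

Restrict also to $L\leqslant\ell<2L$. There are then $O(S/L)$ values of $s$. If any of them occurs in $\Sigma(\phi)$, the condition $h>B^\delta$ gives $S/L\gg S^{(1+\delta)/2}$. We apply Theorem 3.1, with $\delta/2$ in place of $\delta$, to the terms with $k\leqslant S^{\eta/2}$. For larger $k$, both $T$ and $T^*$ are trivially $\ll S^{1+\varepsilon}/k$. Thus, in this range,
$$\sum_s\frac{\ell\,r(h')}{s^2}|U(s)-U^*(s)|\ll\frac L{S^2}\cdot\frac SL\cdot S^{1-\eta/2+\varepsilon}\ll S^{-\eta/3}.$$
As $S\gg B^\delta$, replacing $U$ by $U^*$ changes $\Sigma(\phi)$ by $o(1)$.

Let the $d_i$ be coprime to $Q$, and consider the conditions $t\equiv t_0\pmod M$, $(t,s')=1$, $d_i\mid L_i$. They have density $\varphi(s')/(Ms'd_1d_2d_3)$ if $s,d_1,d_2,d_3$ are pairwise coprime, and are incompatible otherwise. Hence
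$$U^*(s)=\frac{8\varphi(s')}{Ms'}\int\phi(t/s)\sum_{\mathbf d}{}^{\dagger}\prod_i\frac{\chi(d_i)}{d_i}\,\upsilon\Big(\frac{b_id_i^2}{|L_i|}\Big){\rm d}t,$$
where $\dagger$ means that $Qs,d_1,d_2,d_3$ are pairwise coprime.

Write the indicator of $\dagger$ as $\sum_{k_i\mid d_i}\gamma(\mathbf k)$. The function $\gamma$ is multiplicative, is supported on squarefree $k_i$, and has local values of modulus at most 2. On its support, a prime not dividing $Qs$ divides either none or at least two of the $k_i$. So $\sum|\gamma(\mathbf k)|(k_1k_2k_3)^{-2/3}\ll s^\varepsilon$. By partial summation,
$$\sum_d\frac{\chi(d)}d\,\upsilon\Big(\frac{b_ik_i^2d^2}{|L_i|}\Big)=L(1,\chi)+O\big(\min(1,k_i/\sqrt s)\big).$$
It follows that
$$U^*(s)=\frac{8s}M\Big\{\mathfrak S(s')\int\phi+O(s^{-1/7})\Big\},\qquad\mathfrak S(k):=\frac{\varphi(k)}k\prod_{p\nmid Qk}\Big(1+\frac{3\chi(p)}{p-\chi(p)}\Big).\tag{5.5}$$
The error term contributes $O(1)$ to $\Sigma(\phi)$.

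*The sum over $s$.* Write $b_0=h_0\ell_0^2$ with $h_0$ squarefree, and put
$$G(u,v):=\mu(u)^2r(u)\,\mathfrak S(uv)\,1_{(uv,Q)=1}.$$
We must sum $G(u,v)/(h_0\ell_0uv)$ over those $(u,v)=(h',\ell')$ for which $uv^2$ lies in a given invertible class modulo $M/b_0$. Up to shifts of size $O(1/\mathcal L)$, the point $(\log u,\log v)/\mathcal L$ ranges over a triangle of area $(1-3\delta)^2/12$.

Comparing Euler factors shows that $G$ is the convolution of $(u,v)\mapsto r(u)$ with a function $\gamma_1$ satisfying $\sum|\gamma_1(u,v)|/(uv)<\infty$. Thus, for each character $\psi$ modulo $M/b_0$,
$$\sum_{u\leqslant T_1,\ v\leqslant T_2}\frac{G(u,v)\psi(uv^2)}{uv}=\{c_\psi+o(1)\}\log T_1\log T_2\qquad(T_1,T_2\to\infty).$$
Here $c_\psi=0$ unless $\psi$ or $\chi\psi$ is principal. These two characters equal 1 at our class, and they satisfy $\psi(uv^2)=1$ on the support of $G$. For both of them,
$$c_\psi=\Big(\frac{\varphi(Q)}Q\Big)^2E_P,\qquad E_P=\prod_{p>P}\Big(1+\frac{4\chi(p)}p+O(p^{-2})\Big).$$
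Note that $E_P\to1$ as $P\to\infty$.

Approximate the triangle by rectangles, and use $\varphi(M/b_0)=M\varphi(Q)/(b_0Q)$. By (5.5) and the definition of $\varpi_p$, the class $\mathcal C$ contributes
$$\Big\{\tfrac43(1-3\delta)^2E_P\int\phi\cdot\int_{\mathcal C}\prod_{p\leqslant P}\Big(1-\frac1p\Big)^2\omega_p(t/s)\frac{{\rm d}s\,{\rm d}t}{|s|_p^2}+o(1)\Big\}\mathcal L^2.\tag{5.6}$$
Here $\mathcal C$ is viewed as a subset of $\prod_{p\leqslant P}\mathbb Z_p^2$ of measure $M^{-2}$.

*The sum over classes.* By Hilbert reciprocity, $\chi(k')=(a,k)_\infty\prod_{p\leqslant P}(a,k)_p$ for every integer $k\ne0$. Hence (5.4) is equivalent to (2.1), taken over $v=\infty$ and $v\leqslant P$, together with
$$\prod_{p\leqslant P}(a,s)_p=1.$$
Multiplying $(s,t)$ by an inert prime exceeding $P$ reverses this last condition, while preserving $t/s$ and the measure. We may therefore drop the condition and insert a factor $\frac12$.

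The image of ${\rm d}s\,{\rm d}t/|s|_p^2$ on primitive pairs, under $(s,t)\mapsto t/s$, is $(1-1/p)\,{\rm d}x$. As $n\to\infty$, the sum of the main terms in (5.6), divided by $\mathcal L^2$, thus tends to
$$\tfrac23(1-3\delta)^2E_P\int\mathbf b\;\phi(x_\infty)\,{\rm d}x_\infty\prod_{p\leqslant P}\Big(1-\frac1p\Big)^3\omega_p(x_p)\,{\rm d}x_p.$$
By (2.2), this tends to $\frac23(1-3\delta)^2I(\phi)$ as $P\to\infty$. ∎

### 5.5. Proof of Theorem 1.1

Fix a small $\delta>0$, and let $B$ be large in terms of $\delta$. We have $N(B)=\sum_{s\leqslant B}\sum_tn(s,t)$.

By Proposition 5.1, Lemma 5.4 and (5.1), the pairs with $t/s\notin\mathcal Z_\delta$ or $h\leqslant B^\delta$ contribute $O(\delta^{1/2}B\mathcal L^2)$. For the other pairs $Y\asymp_\delta B/(h^2\ell^3)$, so only those with $h^2\ell^3\ll_\delta B$ contribute. By (5.1), the part with $h^2\ell^3>B^{1-\delta}$ is $O(\delta B\mathcal L^2)$.

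In the range that remains, $Y\gg_\delta B^\delta$ and $\sum_{s,t}Y\ll_\delta B\mathcal L^2$. The error terms of Proposition 5.1 are therefore negligible, and
$$N(B)=\tfrac12B\,\Sigma(\omega_\infty1_{\mathcal Z_\delta})+O(\delta^{1/2}B\mathcal L^2).$$

Choose $\phi$ as in Proposition 5.2, with $\phi\ll|f|^{-1/2}$ everywhere and $|\phi-\omega_\infty|\leqslant\delta|f|^{-1/2}$ on $\mathcal Z_\delta$. Since $\varpi\ll r^+(m)$, Lemma 5.4 shows that replacing $\omega_\infty1_{\mathcal Z_\delta}$ by $\phi$ changes $\Sigma$ by $O(\delta^{1/2}\mathcal L^2)$. Also $I(\phi)=I(\omega_\infty)+O(\delta^{1/2})$. Applying Proposition 5.2 and letting $\delta\to0$, we obtain
$$N(B)=\{\tfrac13I(\omega_\infty)+o(1)\}B\mathcal L^2.\tag{5.7}$$

It remains to compare this with the conjectured constant $\alpha\beta\,\omega_H(\widetilde X(\mathbb A)^{\rm Br})$.

Geometrically, the boundary of the affine surface (1.1) in $\widetilde X$ is a chain of five curves. The middle one, $E_3$, is the line at infinity. Let $E_2$ be the sum of its two conjugate neighbours, and $E_1$ the sum of the two ends. The plane at infinity pulls back to the anticanonical divisor $E_1+2E_2+3E_3$, and
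$$E_1^2=E_2^2=-4,\quad E_3^2=-1,\quad E_1E_2=E_2E_3=2,\quad E_1E_3=0.$$

The affine surface has trivial Picard group. Indeed, its closed fibres over the $x$-line are integral, and its generic fibre is a conic with no rational point from which a point of degree 2 has been removed. Since their intersection matrix is non-singular, $E_1,E_2,E_3$ form a basis of ${\rm Pic}\,\widetilde X$.

Any other prime divisor, of class $\sum n_iE_i$, meets $E_1$, $E_2$ and the fibre $E_2+2E_3$ non-negatively. This forces $n_1,n_2,n_3\geqslant0$. So the $E_i$ generate the effective cone, and
$$\alpha=\frac1{2!\cdot1\cdot2\cdot3}=\frac1{12}.$$

The group ${\rm Br}\,\widetilde X/{\rm Br}\,\mathbb Q$ has order $\beta=4$ and is generated by the algebras $(a,x-a_i)$; see [19; §7.1]. Thus (2.1) is the Brauer–Manin condition, and $\alpha\beta=1/3$.

The geometric Picard group has rank 7 and splits over $\mathbb Q(\sqrt a)$, so its $L$-function is $\zeta(\cdot)^3L(\cdot,\chi)^4$. The convergence factors in (2.2) are therefore Peyre's, and $I(\omega_\infty)=\omega_H(\widetilde X(\mathbb A)^{\rm Br})$. This measure is positive, since the Brauer–Manin set is open and contains the rational point $(a_1,0,0)$. Theorem 1.1 now follows from (5.7). ∎
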